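# Peeling to the log-density threshold: Minimum p-Union and Densest k-Subhypergraph in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $r\ge2$ and $\varepsilon>0$. For arbitrary $n$-vertex hypergraphs of rank $r$, we give deterministic polynomial-time algorithms with approximation ratio $O(n^{(\sqrt r-1)/(\sqrt r+1)+\varepsilon})$ for Minimum $p$-Union and $O(n^{(r-1)/4+\varepsilon})$ for Densest $k$-Subhypergraph. These are the exponents predicted by the log-density framework. They equal those of the known Sherali–Adams integrality gaps, and they are optimal under the Hypergraph Dense versus Random conjecture. In the worst case they had been attained only for graphs. This settles an open problem of Chlamtáč, Dinitz, Konrad, Kortsarz and Rabanca.

## 1. Introduction

A hypergraph has *rank at most $r$* if its edges are nonempty sets of at most $r$ vertices. We write $n\ge 2$ for the number of vertices. A vertex set *spans* the edges that it contains. We study two problems.

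- **Minimum $p$-Union (M$p$U):** choose $p$ edges whose union is as small as possible.
- **Densest $k$-Subhypergraph (D$k$SH):** choose $k$ vertices spanning as many edges as possible.

### Previous results

For graphs, the best known ratios are $n^{1/4+\varepsilon}$ for D$k$SH (Bhaskara, Charikar, Chlamtáč, Feige and Vijayaraghavan [3]) and $n^{3-2\sqrt2+\varepsilon}$ for M$p$U (Chlamtáč, Dinitz and Krauthgamer [7]). Both match the *log-density threshold*, which is the gap at which counting small subgraphs stops detecting a dense subgraph planted in a random graph.

For rank $r$ the corresponding thresholds are $n^{(r-1)/4}$ and $n^{(\sqrt r-1)/(\sqrt r+1)}$. Chlamtáč, Dinitz, Konrad, Kortsarz and Rabanca [6] left open whether algorithms can attain them. Chlamtáč and Manurangsi [9] proved matching Sherali–Adams integrality gaps. They noted that matching algorithms were known only for semi-random instances when $r=3$, and not at all when $r\ge4$.

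To our knowledge, the best worst-case results for $r\ge3$ were as follows.

- **M$p$U.** The ratio for $r=3$ was $\tilde O(n^{2/5})$ [6]. In terms of the number $m$ of edges there is an $O(m^{1/4+\varepsilon})$-approximation [8]. For $r\ge4$ we know of no published bound in terms of $n$ better than the elementary $O(n^{1-1/r})$, which every feasible solution achieves.
- **D$k$SH.** The ratio for $r=3$ was $O(n^{0.697831+\varepsilon})$ [6], and the preprint [2] announced $n^{0.61802\ldots}$. For general $r$, Taylor [11] obtained $O(n^{(r-1)/2-1/(2r)+\varepsilon})$.

### New results

Throughout, $r\ge2$ and $\varepsilon\in(0,1]$ are fixed. The algorithms in Theorems 1 and 2 are deterministic and take $n^{O_r(1/\varepsilon^2)}$ steps.

**Theorem 1.** M$p$U on hypergraphs of rank at most $r$ can be approximated within
$$O\!\left(n^{\frac{\sqrt r-1}{\sqrt r+1}+\varepsilon}\right).$$

**Theorem 2.** Write $k=n^\gamma$. D$k$SH on hypergraphs of rank at most $r$, with arbitrary nonnegative edge weights, can be approximated within
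$$O\!\left(n^{(r-1)\gamma(1-\gamma)+\varepsilon}\right)\le O\!\left(n^{(r-1)/4+\varepsilon}\right).$$

The table compares exponents of $n$, omitting $\varepsilon$.

| Problem | Rank | Previous | This paper |
|---|---|---|---|
| M$p$U | $3$ | $0.4$ | $2-\sqrt3\approx0.268$ |
| M$p$U | $r\ge4$ | $1-1/r$ (elementary) | $(\sqrt r-1)/(\sqrt r+1)$ |
| D$k$SH | $3$ | $0.698$ ($0.618$ announced) | $1/2$ |
| D$k$SH | $r\ge4$ | $(r-1)/2-1/(2r)$ | $(r-1)/4$ |

Both theorems are unconditional, and their proofs use no external results. Section 7 discusses their optimality, which is conditional.

### Method and credit

Our starting point is the work of Chen, Hu, Wang and Ye [5] on supermodular maximization. They combine two ideas. The first is to peel greedily and to analyse the process against a part of the optimum in which every element has a large marginal value. The second is that fixing a set of elements lowers the rank by one. They obtain the exponent $(r-1)/2$, which Corollary 7 halves.

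We iterate these ideas, using the *layers removed by peeling* as the next sets to fix. Let $H$ be the vertex set of a hidden dense subhypergraph with large minimum degree. We measure a vertex set $A$ by the potential $|A\cap H|/|A|^\gamma$, and distinguish two situations.

- If we meet a large set of high potential, we restrict the instance to it. The instance shrinks by a polynomial factor, so this happens only a constant number of times.
- Otherwise, we can condition on a vertex of any large set almost for free. This cuts the edges at $A$ into pieces with few vertices. Peeling the pieces yields either a dense subhypergraph or a layer of much higher potential than $A$. The potential is bounded, so it cannot keep growing.

Greedy peeling goes back at least to [1, 4]. Setting aside the vertices of highest degree is from [10], and [6] treats these vertices by lowering the rank. Comparing $|A\cap H|$ with $|A|^\gamma$ is the log-density idea of [3]. The new ingredient is the dichotomy above, together with inequalities (5) and (6) below. It replaces the caterpillar constructions of [3] and works in every rank.

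## 2. The main technical theorem

An *$r$-partite system* is a finite set $E$ of edges, each with one endpoint in each of $r$ disjoint vertex sets, called *parts*. Distinct edges may have the same endpoints. For $F\subseteq E$ we use the following notation.

- $V_i(F)$ is the set of endpoints of $F$ in part $i$.
- For a subset $T$ of one part, $F[T]$ is the set of edges of $F$ with an endpoint in $T$. We write $F[v]$ for $F[\{v\}]$, so $|F[v]|$ is the degree of $v$.
- The *width* of $F$ is $w(F)=\max_i|V_i(F)|$.
- The *density* of a nonempty $F$ is $d(F)=|F|/w(F)$.

Let $K\ge1$ be an integer and let $\gamma\in[0,1]$. Define
$$n_i(E)=\max\{K,|V_i(E)|\},\qquad k_i(E)=\lceil n_i(E)^\gamma\rceil,$$
$$q_\gamma(E)=\max_{P\subseteq E}\ \frac{|P|}{\prod_{i=1}^r\max\{|V_i(P)|,\,k_i(E)\}}.$$
Thus $q_\gamma(E)$ is the largest "edge probability" of a subsystem whose $i$th part is counted as having at least $k_i(E)$ vertices.

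**Theorem 3.** Fix integers $r,h\ge1$. There is a deterministic algorithm $\mathrm{Dense}_r$ with the following properties. Its input consists of integers $N\ge2$ and $1\le K\le N$, and a nonempty $r$-partite system $E$ with $|E|\le N$. It runs in time $O_{r,h}(N^{O(r^2h^2)})$. It returns a nonempty $F\subseteq E$ with $w(F)\le K$ such that, for every $\gamma\in[0,1]$,
$$d(F)\ \ge\ \frac{q_\gamma(E)\,K^{\gamma(r-1)}}{\Lambda_r}.$$
Here $1\le\Lambda_r=O_{r,h}\big((\tau L)^{r+1}\big)$, where
$$\tau=N^{1/h},\qquad L=1+\lfloor\log_2N\rfloor .$$

Sections 3–5 prove this theorem. The parameters $N,K,h$ stay the same in all recursive calls. The algorithm does not use $\gamma$.

## 3. Three operations

Let $F$ be a nonempty system with $|F|\le N$. All ties are broken in a fixed way.

### Trimming

Let $b_1,\dots,b_r$ be positive integer targets. For $i=1,\dots,r$ in turn, keep only the edges at the $b_i$ vertices of highest current degree in part $i$. Keep all edges if that part has fewer than $b_i$ vertices. By averaging at each step, the result $F'$ satisfies
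$$|V_i(F')|\le b_i\ \text{ for all } i,\qquad |F'|\ge|F|\prod_{i=1}^r\frac{b_i}{\max\{b_i,|V_i(F)|\}}.\tag{1}$$
We write $\mathrm{Trim}(F)$ for the result when every target is $K$.

### Peeling

While edges remain, choose a vertex $v$ of minimum positive degree, from any part, and delete the set $F_v$ of remaining edges at $v$. The sets $F_v$ partition $F$. The nonempty sets of remaining edges that occur in this process, including $F$ itself, are the *stages* of $F$.

**Lemma 4.** Let $D$ be the largest density of a stage of $F$.

(a) Every chosen vertex $v$ has $|F_v|\le D$.

(b) Every $P\subseteq F$ has $|P|\le D\sum_i|V_i(P)|$.

*Proof.* In a stage $F'$, the vertices of the largest set $V_i(F')$ have average degree $d(F')\le D$. This gives (a). Each edge of $P$ lies in $F_v$ for one of its own endpoints $v$, so (b) follows from (a). ∎

For $1\le i\le r$ and $0\le\ell<L$, the set
$$B=\{v\in V_i(F): v\text{ is chosen and }2^\ell\le|F_v|<2^{\ell+1}\}$$
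is called a *layer* of $F$ of index $\ell$, provided it is nonempty. There are at most $rL$ layers, they partition the chosen vertices, and each satisfies $2^\ell|B|\le|F|$.

### Splitting

The *splitting tree* of $F$ has depth $r$. Its nodes are nonempty edge sets, and its root is $F$. Let $X$ be a node at depth $i-1$, where $1\le i\le r$. Its *buckets* are the nonempty sets
$$T=\{v\in V_i(X):2^\ell\le|X[v]|<2^{\ell+1}\},\qquad 0\le\ell<L .$$
A bucket of index $\ell$ satisfies $2^\ell|T|\le|X|$. Each bucket gives children of $X$ as follows.

- If $|T|\le K$, the bucket is *small* and gives the single child $X[T]$.
- If $|T|>K$, the bucket is *large* and gives one child $X[v]$ for each $v\in T$.

The children partition $X$, and each has at most $K$ vertices in part $i$. Hence the leaves partition $F$, and **every leaf has width at most $K$**.

## 4. The algorithm

$\mathrm{Dense}_1(E)$ returns $E[v]$ for a vertex $v$ of maximum degree. This degree is at least $|P|/|V_1(P)|$ for every nonempty $P\subseteq E$. So Theorem 3 holds for $r=1$ with $\Lambda_1=1$.

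For $r\ge2$, $\mathrm{Dense}_r(E)$ performs the following steps and returns the densest set that it records.

**Step 1 (high degrees).** For each $i$, let $Z_i$ consist of the $\min\{K,|V_i(E)|\}$ vertices of highest degree in $V_i(E)$. Record $\mathrm{Trim}(E[Z_i])$.

**Step 2 (lower the rank).** For each $i$, start with $R=E[Z_i]$, $U=\emptyset$ and $s=0$. While $R\neq\emptyset$ and $s<K$:

- regard $R$ as an $(r-1)$-partite system by ignoring part $i$, and run $\mathrm{Dense}_{r-1}$ on it;
- move the returned edges from $R$ to $U$, and add their $(r-1)$-partite width to $s$.

Then peel $U$ as an $r$-partite system, and record $\mathrm{Trim}(U')$ for every stage $U'$.

**Step 3 (split and peel).** Let $G$ be the set of edges of $E$ with no endpoint in $Z_1\cup\dots\cup Z_r$. Let $\mathcal A_0$ be the family of all singletons $\{v\}$ with $v\in\bigcup_iV_i(G)$. For $t=0,\dots,h-1$, form $\mathcal A_{t+1}$ by doing the following for every $A\in\mathcal A_t$:

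- build the splitting tree of $G[A]$;
- peel each leaf, record all its stages, and put all its layers into $\mathcal A_{t+1}$.

**Step 4 (restrict).** For each $i$, and each large bucket $T$ in part $i$ that occurred in Step 3 and has $|T|\le n_i(E)/\tau$, record $\mathrm{Dense}_r(E[T])$.

Every recorded set is a nonempty subset of $E$ of width at most $K$.

**Running time.** A call in Step 4 has $n_i(E[T])=|T|\le n_i(E)/\tau$, and no other $n_j$ increases. The product $\prod_j n_j$ lies between $1$ and $N^r=\tau^{rh}$. Therefore
$$\text{a chain of consecutive nested Step 4 calls has length at most } rh.\tag{2}$$
Calls in Step 2 lower the rank, so the whole recursion has depth $O(r^2h)$.

The nodes at any one depth of a splitting tree are disjoint. So the tree has at most $rN$ buckets, and its leaves have at most $N$ layers in total. It follows that $|\mathcal A_t|\le rN^{t+1}$. Step 2 makes at most $rN$ calls. Each invocation therefore takes $O_{r,h}(N^{O(h)})$ steps, counting a recursive call as one step. This gives the stated running time.

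## 5. Analysis

We use induction on $r$. Let $r\ge2$, fix $\gamma$, and consider one invocation $\mathrm{Dense}_r(E)$. Let $\rho$ be the density of its output, so that every recorded set has density at most $\rho$. Write
$$n_i=n_i(E),\quad k_i=k_i(E),\quad q=q_\gamma(E),\quad Q=qK^{\gamma(r-1)},\quad M=q\prod_{i=1}^rk_i .$$
Note that $q>0$ and $K^\gamma\le n_i^\gamma\le k_i\le2n_i^\gamma$.

**Lemma 5.** At least one of the following holds.

(A) $\rho\ge Q/(2^{r+2}r^2\Lambda_{r-1})$.

(B) Step 4 makes a call on some $E[T]$ with $q_\gamma(E[T])\ge q/(2r)$.

(C) $\rho\ge Q/\big(r^2(4\tau L)^{r+1}\big)$.

*Proof.* Take an edge set attaining the maximum in the definition of $q$, and trim it with targets $k_1,\dots,k_r$. By (1), this gives $P^0\subseteq E$ with
$$|P^0|\ge M,\qquad|V_i(P^0)|\le k_i\ \text{ for all } i.$$

### Case 1: $|P^0[Z_i]|\ge M/(2r)$ for some $i$

We prove (A). Put $P'=P^0[Z_i]$, and consider the final values of $U$ and $s$ in Step 2 for this $i$. We have $s<2K$ and $w(U)\le\max\{K,s\}$. By (1), trimming a stage of $U$ keeps at least a $2^{-r}$ fraction of its edges, and it does not increase the width. Hence $\rho\ge2^{-r}D$, where $D$ is the largest density of a stage of $U$.

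If $|P'\cap U|\ge M/(4r)$, then Lemma 4(b) gives
$$D\ge\frac{M}{4r\sum_jk_j}\ge\frac{q\prod_jk_j}{4r^2\max_jk_j}\ge\frac{Q}{4r^2}.$$

Otherwise $|P'\cap R|>M/(4r)$ throughout the loop. Then $R$ never becomes empty, so the loop ends with $s\ge K$, and $w(U)\le s$. At each call we have $k_j(R)\le k_j$ and $|V_j(P'\cap R)|\le k_j$ for $j\ne i$. As an $(r-1)$-partite system, $R$ therefore satisfies
$$q_\gamma(R)\ge\frac{M}{4r\prod_{j\ne i}k_j}=\frac{qk_i}{4r}\ge\frac{qK^\gamma}{4r}.$$
By the induction hypothesis, each returned set has $(r-1)$-partite density at least $Q/(4r\Lambda_{r-1})$. These sets are disjoint and their $(r-1)$-partite widths sum to $s$. Thus
$$D\ge d(U)\ge\frac{|U|}{s}\ge\frac{Q}{4r\Lambda_{r-1}}.$$
In both subcases (A) follows.

### A hidden subsystem of large minimum degree

From now on assume that Case 1 does not apply. Then $|P^0\cap G|>M/2$. Define
$$\delta_i=\frac{M}{2rk_i}=\frac q{2r}\prod_{j\ne i}k_j .$$
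Start from $P^0\cap G$. As long as a vertex of some part $i$ has positive degree less than $\delta_i$, delete its edges. This deletes at most $\sum_ik_i\delta_i=M/2$ edges, so a nonempty set $P\subseteq G$ remains.

Let $H=\bigcup_iV_i(P)$. Then $H$ has at most $k_i$ vertices in part $i$, and
$$|P[A]|\ge\delta_i\,|A\cap H|\qquad\text{for every subset } A\text{ of part } i.\tag{3}$$

### Case 2: some large bucket $T$ in Step 3 has $|T\cap H|>2\tau|T|^\gamma$

We prove (B). Suppose that $T$ lies in part $i$. Then $2\tau|T|^\gamma<k_i\le2n_i^\gamma$. Since $|T|\le n_i$ and $\gamma\le1$,
$$\frac{n_i}{|T|}\ge\left(\frac{n_i}{|T|}\right)^{\gamma}>\tau .$$
So Step 4 makes a call on $E[T]$.

We use $P[T]$ in the definition of $q_\gamma(E[T])$. We have $V_i(P[T])=T\cap H$ and $k_i(E[T])=\lceil|T|^\gamma\rceil\le|T\cap H|$. So the $i$th factor in the denominator is $|T\cap H|$. For $j\ne i$, the $j$th factor is at most $k_j$. By (3),
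$$q_\gamma(E[T])\ge\frac{\delta_i|T\cap H|}{|T\cap H|\prod_{j\ne i}k_j}=\frac q{2r}.$$

### Case 3: every large bucket $T$ in Step 3 has $|T\cap H|\le2\tau|T|^\gamma$

We prove (C). Since $G\ne\emptyset$, each family $\mathcal A_t$ is nonempty. Each of its members is a nonempty subset of some $V_i(G)$. Define the potential
$$\phi_t=\max_{A\in\mathcal A_t}\frac{|A\cap H|}{|A|^\gamma}.$$
We have $\phi_0=1$, because $P$ is a nonempty subset of $G$. Also $\phi_h\le N$.

Fix $t<h$. Let $A\in\mathcal A_t$ attain $\phi_t$, let $i$ be its part, and put $F=G[A]$. We bound $|F\cap P|$ from below and from above.

*Lower bound.* Let $v\in A$. Since $v\notin Z_i$, we have $|Z_i|=K$ and $|E[Z_i]|\ge K|E[v]|$. The set recorded in Step 1 has width at most $K$ and density at most $\rho$. By (1),
$$\rho K\ge|\mathrm{Trim}(E[Z_i])|\ge K\,|E[v]|\prod_{j\ne i}\frac K{n_j}.$$
Summing over $v\in A$ gives $|F|\le|A|\,\rho\prod_{j\ne i}(n_j/K)$. Using (3) and $k_j\ge n_j^\gamma$, we obtain
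$$|F\cap P|\ \ge\ \delta_i\,\phi_t|A|^\gamma\ \ge\ \frac{q\,\phi_t}{2r}\Big(|A|\prod_{j\ne i}n_j\Big)^{\gamma}\ \ge\ \frac{Q\,\phi_t}{2r\rho^\gamma}\,|F|^\gamma.\tag{4}$$

*The cost of splitting.* Call a node of the splitting tree of $F$ *live* if it contains an edge of $P$. Let $X$ be a live internal node. We bound the sum of $|Y|^\gamma$ over its live children $Y$, one bucket at a time.

A small bucket gives one child and contributes at most $|X|^\gamma$. For a large bucket $T$ of index $\ell$, the child $X[v]$ can be live only if $v\in T\cap H$. By the assumption of Case 3, this bucket contributes at most
$$|T\cap H|\,2^{(\ell+1)\gamma}\le2\tau\big(2^{\ell+1}|T|\big)^\gamma\le4\tau|X|^\gamma .$$
There are at most $L$ buckets, and the parent of a live node is live. Iterating over the $r$ levels gives
$$\sum_{X\text{ a live leaf}}|X|^\gamma\le(4\tau L)^r\,|F|^\gamma.\tag{5}$$

*Peeling a leaf.* Let $X$ be a leaf, and let $B$ be a layer of $X$ of index $\ell$. All stages of $X$ are recorded, so Lemma 4(a) gives $2^\ell\le\rho$. Also $B\in\mathcal A_{t+1}$, so $|B\cap H|\le\phi_{t+1}|B|^\gamma$.

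The peeled set $X_v$ can meet $P$ only if $v\in H$. Therefore
$$\sum_{v\in B}|X_v\cap P|\ \le\ 2^{\ell+1}\phi_{t+1}|B|^\gamma\ =\ 2\phi_{t+1}\,2^{\ell(1-\gamma)}\big(2^\ell|B|\big)^\gamma\ \le\ 2\phi_{t+1}\,\rho^{1-\gamma}|X|^\gamma .$$
Summing over the at most $rL$ layers gives
$$|X\cap P|\le2rL\,\phi_{t+1}\,\rho^{1-\gamma}|X|^\gamma.\tag{6}$$

*Growth of the potential.* The live leaves cover $F\cap P$. Combining (4), (5) and (6),
$$\frac{Q\,\phi_t}{2r\rho^\gamma}\,|F|^\gamma\le2rL\,(4\tau L)^r\,\phi_{t+1}\,\rho^{1-\gamma}\,|F|^\gamma .$$
Since $F\ne\emptyset$, this means that
$$\phi_{t+1}\ge\lambda\,\phi_t,\qquad\text{where }\ \lambda=\frac{Q}{4r^2L(4\tau L)^r\rho}.$$
This holds for every $t<h$, so $\lambda^h\le\phi_h\le N=\tau^h$. Hence $\lambda\le\tau$, which is (C). ∎

**Proof of Theorem 3.** Start at the top invocation, on $E$. Whenever (B) holds, pass to the call that it provides. By (2), after at most $rh$ such moves we reach an invocation on a system $E^*$ for which (A) or (C) holds. Moreover,
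$$q_\gamma(E^*)\ge(2r)^{-rh}q_\gamma(E).$$
The output of an invocation is at least as dense as the output of each of its Step 4 calls. So the theorem holds with
$$\Lambda_r=(2r)^{rh}\max\big\{2^{r+2}r^2\Lambda_{r-1},\ r^2(4\tau L)^{r+1}\big\}.$$
By induction on $r$, this is $O_{r,h}((\tau L)^{r+1})$. ∎

## 6. The approximation algorithms

Consider a hypergraph of rank at most $r$ on a set $V$ of $n$ vertices. Take $r$ copies of $V$ as the parts. Write each edge as one $r$-tuple listing all its vertices, repeating a vertex if necessary. This gives an $r$-partite system with two properties:

- the edges spanned by $k$ vertices form a set of width at most $k$;
- the union of any edge set $F$ has at most $r\,w(F)$ vertices of $V$.

A hypergraph without repeated edges has at most $n^r$ edges. To handle weights, we allow repeated edges, up to a total of $N=2n^{2r}$. Set $h=\lceil4r(r+1)/\varepsilon\rceil$ and $\Lambda=\Lambda_r$. Then $\tau^{r+1}=O(n^{\varepsilon/2})$, so
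$$\Lambda\log n=O(n^\varepsilon).$$

Both main theorems follow from one bicriteria statement.

**Lemma 6.** Given an integer $1\le K\le n$, one can find in time $n^{O_r(1/\varepsilon^2)}$ an edge set $U$ with $w(U)\le2K$ and the following property. If some $k=n^\gamma$ vertices span at least $p>0$ edges, then
$$|U|\ge\frac p2\,\min\left\{1,\ \frac{K^{1+\gamma(r-1)}}{\Lambda\,k^r}\right\}.$$

*Proof.* Repeatedly run $\mathrm{Dense}_r$ on the remaining edges and move its output to $U$. Stop when no edges remain or the widths of the outputs sum to at least $K$. Then $w(U)\le2K$.

Suppose that $|U|<p/2$. Then the set $R$ of remaining edges always contains more than $p/2$ edges spanned by the $k$ vertices. In particular, the process stops because the widths sum to at least $K$.

At every call, $n_i(R)\le n$ and hence $k_i(R)\le k$. So $q_\gamma(R)\ge p/(2k^r)$. By Theorem 3, every output has density at least $pK^{\gamma(r-1)}/(2\Lambda k^r)$. Multiplying by the total width proves the lemma. ∎

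### Proof of Theorem 1

We run the following procedure for every $k\in\{1,\dots,n\}$ and keep the best result. Write $k=n^\gamma$ and set
$$x=1+\gamma(r-1),\qquad K=\lceil k^{r/x}\rceil .$$
Since $r\gamma\le x$, we have $K\le n$. Repeatedly apply Lemma 6 to the edges not yet chosen, and choose the edges that it returns. Stop when at least $p$ edges have been chosen, and discard any surplus. Each round chooses at least one edge, so there are at most $p\le n^r$ rounds.

Now let $k$ be the optimum value. If $p'>0$ edges are still needed, then the optimal $k$ vertices span at least $p'$ unchosen edges. Since $K^x\ge k^r$, the next round chooses at least $p'/(2\Lambda)$ edges. Hence there are $O(\Lambda\log n)$ rounds. Each adds at most $2rK$ vertices to the union, so the approximation ratio is $O(n^\varepsilon K/k)$.

Finally, $K/k\le2n^{\gamma(r/x-1)}$. Substituting $\gamma=(x-1)/(r-1)$ and using $x+r/x\ge2\sqrt r$ gives
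$$\gamma\left(\frac rx-1\right)=\frac{r+1-x-r/x}{r-1}\le\frac{(\sqrt r-1)^2}{r-1}=\frac{\sqrt r-1}{\sqrt r+1}.\qquad∎$$

### Proof of Theorem 2

If $k<r$, use exhaustive search. Otherwise, let $W$ be the largest edge weight. We may assume that $W>0$, and the optimum is at least $W$.

Replace each edge of weight $\omega$ by $\lfloor2n^r\omega/W\rfloor$ copies, each worth $W/(2n^r)$. No vertex set gains weight, and none loses more than $W/2$. At the cost of a factor $2$, we may therefore assume that the instance is unweighted and has at most $N$ edges. Let $p$ be its optimum.

Lemma 6 with $K=k$ gives a set $U$ with $w(U)\le2k$ and
$$|U|\ge\frac{p}{2\Lambda\,k^{(r-1)(1-\gamma)}} .$$
Trim $U$ with every target equal to $\lfloor k/r\rfloor$, which is at least $k/(2r)$. By (1), at least $(4r)^{-r}|U|$ edges remain. Their union has at most $k$ vertices, and we pad it to exactly $k$. Since $k^{(r-1)(1-\gamma)}=n^{(r-1)\gamma(1-\gamma)}$, the theorem follows. ∎

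### A consequence for supermodular functions

Following [5], call $f:2^V\to\mathbb R_{\ge0}$ *$r$-decomposable* if it is a sum of nonnegative supermodular functions, each depending on at most $r$ elements. For monotone such $f$, [5] maximizes $f(S)$ subject to $|S|\le k$ within a factor $O(n^{(r-1)/2})$.

**Corollary 7.** Given $r$ and a rational-valued oracle for a monotone $r$-decomposable $f$, this problem can be approximated within $O(n^{(r-1)/4+\varepsilon})$ in polynomial time. The decomposition need not be given.

*Proof.* By [5, Proposition B.1], $g=f-f(\emptyset)$ is also $r$-decomposable. An approximation for $g$ is an approximation for $f$ with the same ratio.

Consider the linear program with variables $g_e(T)$ for $T\subseteq e\subseteq V$ and $|e|\le r$. Require each $g_e$ to be nonnegative and supermodular, and require
$$\sum_eg_e(S\cap e)=g(S)\qquad\text{whenever }|S|\le r.$$
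This program is feasible and has polynomial size, so we can find a solution. Both sides of the equation are multilinear polynomials of degree at most $r$ in the indicator vector of $S$. Hence the equation holds for all $S$.

Taking $S=\emptyset$ shows that $g_e(\emptyset)=0$. Nonnegativity and supermodularity then make each $g_e$ monotone.

Give each nonempty $T$ with $|T|\le r$ the weight $\sum_{e\supseteq T}g_e(T)$. A set $S$ then spans total weight
$$\sum_e\ \sum_{T\subseteq S\cap e}g_e(T),$$
which lies between $g(S)$ and $2^rg(S)$. Now apply Theorem 2. ∎

## 7. Optimality of the exponents

The lower bounds in this section are due to earlier work. We include them to show that they meet our upper bounds.

Chlamtáč and Manurangsi [9] proved integrality gaps for $\tilde\Omega(\log n)$ rounds of Sherali–Adams on $r$-uniform hypergraphs. For M$p$U the gap is $n^{(\sqrt r-1)/(\sqrt r+1)-o(1)}$. For D$k$SH with $k=n^\gamma$ it is $n^{(r-1)\gamma(1-\gamma)-o(1)}$, for every fixed $\gamma\in(0,1)$. Theorems 1 and 2 match these exponents.

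The Hypergraph Dense versus Random conjecture [8] concerns constants $0<\beta<\alpha<r-1$ and sizes $k$ with $k^{1+\beta}\le n^{(1+\alpha)/2}$. It asserts that no polynomial-time algorithm distinguishes, with high probability, between

- a random $r$-uniform hypergraph with edge probability $n^{\alpha-(r-1)}$, and
- an adversarial $r$-uniform hypergraph containing a $k$-vertex subhypergraph of average degree $k^\beta$.

Put $K_0=n^{1-\alpha/(r-1)}$. In the random hypergraph, a set of $s\le K_0$ vertices spans at most $s$ edges in expectation. By a Chernoff bound and a union bound, with high probability every such set spans $O(s\log n)$ edges. Consider two choices of parameters, both with $k\le\sqrt n$.

- For D$k$SH, take $\alpha=(r-1)/2$ and $k=K_0=\sqrt n$.
- For M$p$U, take $\alpha=\sqrt r-1$, $k=n^{1/(\sqrt r+1)}$ and $p=k^{1+\beta}/r$. Here $p\le k^{1+\alpha}=K_0$.

For each choice, the optima of the two kinds of instance differ by a factor $\Omega(k^\beta/\log n)$. As $\beta\to\alpha$, the exponent of $n$ in this gap tends to $(r-1)/4$ and $(\sqrt r-1)/(\sqrt r+1)$, respectively. Under the conjecture, neither exponent can be lowered. Theorems 1 and 2 then determine the optimal approximation exponents of both problems for every fixed rank.
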